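\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.08in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Lex}[1]{\mathcal L_{#1}^{\exists}}
\newcommand{\Lthick}[1]{\mathcal L_{#1}^{\forall,\delta}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\rim}{\operatorname{rim}}
\newcommand{\Tr}{\operatorname{Tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\title{Hilbert Transforms and Unconditional Branch Decompositions\\
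on Two-Dimensional Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a hyperbolic group of virtual cohomological dimension at most
two. We prove that every finite open cover of its Gromov compactification
has a subordinate partition of $\Gamma$ whose Fourier projections are bounded
on $L^p(\widehat\Gamma)$ for all $1<p<\infty$. This extends the $L^p$ theorem
for free Hilbert transforms to random hyperbolic groups, including those with
property~(T). The proof combines a multiplier criterion, valid in every
hyperbolic group and requiring no exact Cotlar identity, with a construction
of self-similar interfaces.
\end{abstract}

\section*{Introduction}

By the theorem of M.~Riesz, the map
\[
 \sum_k a_ke^{ikt}\longmapsto\sum_k\operatorname{sgn}(k)\,a_ke^{ikt}
\]
is bounded on $L^p(\mathbb T)$ for $1<p<\infty$. Thus a bounded Fourier
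projection separates the two ends of $\mathbb Z$. Mei and Ricard \cite{MR}
proved the corresponding theorem for free groups, with the sign of $k$
replaced by a function of the first letter of a reduced word. We study the
same problem for a hyperbolic group $\Gamma$, where first letters are
ambiguous and the boundary is usually connected.

Let $L^p(\widehat\Gamma)$ be the noncommutative $L^p$-space of the group von
Neumann algebra. For $\cE\subset\Gamma$, let $P_{\cE}$ be the Fourier
multiplier with symbol $\one_{\cE}$. Call $\cE$ \emph{admissible} if $P_{\cE}$
is bounded on $L^p(\widehat\Gamma)$ for all $1<p<\infty$. A finite partition
of $\Gamma$ into admissible sets is an \emph{unconditional decomposition}:
\[
 \Big\|\sum_i\varepsilon_iP_{\cE_i}x\Big\|_p\leq C_p\|x\|_p,
 \qquad |\varepsilon_i|\leq1,\quad 1<p<\infty .
\]
The substitutes for first-letter sets in a $\delta$-hyperbolic Cayley graph
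are the thin and thick branches of a subset $A$ of a sphere $S_n(e)$:
\begin{align*}
 \Lex A&=\{g:\text{some geodesic $[e,g]$ meets $A$}\},\\
 \Lthick A&=\bigcup_{a\in A}\{g:\text{every geodesic $[e,g]$ meets the open
 ball $B_\delta(a)$}\}.
\end{align*}
Mei \cite{Mei} showed that well separated thin branches are
$L^4$-unconditional on their span. He obtained decompositions of the whole
space when these branches have finite complement, and more generally when
Gromov products between different parts are bounded. In a one-ended group
these hypotheses force one part to be cofinite. Our main theorem needs
neither hypothesis.

\paragraph{Theorem A: unconditional decompositions
(Theorem~\ref{thm:main} and Corollary~\ref{cor:branches}).}
Let $\Gamma$ be a hyperbolic group of virtual cohomological dimension at most
two. For every open cover $G_1,\dots,G_k$ of
$\overline\Gamma=\Gamma\sqcup\partial\Gamma$, there is a partition of $\Gamma$
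into admissible sets $\cE_i\subset G_i$. In particular, every
$A\subset S_n(e)$ has an admissible set $\cE$ with
\[
 \Lex A\subset\cE\subset\Lthick A .
\]

Consequently, any two disjoint closed subsets of $\partial\Gamma$ are
separated by a Hilbert transform: a symbol with values $\pm1$, equal to $1$
near the first set and to $-1$ near the second, which is a multiplier for all
$1<p<\infty$. The theorem covers torsion-free finitely presented $C'(1/6)$
groups and random groups at every density below $1/2$. Among the latter are
Kazhdan groups, which have no nontrivial actions on trees. The branches
themselves cannot be used: $\Lex A$ may fail to be admissible even in a free
group (Example~\ref{ex:exact}).

Theorem~A rests on a criterion with no restriction on dimension. Informally,
a \emph{one-way wall} is a quasiconvex set $W\ni e$ whose translates never run
together for long in opposite directions, and merge once they have run
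together for long in the same direction. A symbol is \emph{carried} by $W$ if
it changes value only near $W$ and its translates merge in the same way.
See Definition~\ref{def:wall}.

\paragraph{Theorem B: symbols carried by one-way walls
(Theorem~\ref{thm:wall}).}
On any hyperbolic group, a symbol $m:\Gamma\to\{-1,1\}$ carried by a one-way
wall is a bounded multiplier of $L^p(\widehat\Gamma)$ for all $1<p<\infty$.

\medskip
For these symbols, Cotlar's identity may fail by an error of size one at
arbitrarily high frequencies. The error comes from collisions between
translates of $W$. We control it by two square functions which record where a
geodesic leaves the wall, and we estimate the multiplier and both square
functions in a single induction.

That induction follows the scheme of \cite{MR}. The factorized Cotlar
identity is due to Gonz\'alez-P\'erez, Parcet, and Xia \cite{GPX}, who derive
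it from actions on tree-like spaces. Lu and Xia treat Coxeter groups,
buildings, and graph products \cite{LX25,LX26}. In \cite{LX26} a Haagerup
inequality absorbs the low frequencies; we use rapid decay in a similar way.
The pairing of a thin and a thick cutoff comes from \cite{Mei}. Our square
functions are modelled on those of \cite{RdF,JMP}, and we use Pisier's
inequality for $p$-orthogonal sums \cite{Pi}. The construction of walls adapts
three known ideas: general position for translates of a boundary \cite{Ku},
the successive corrections that produce Markov partitions \cite{Bo}, and the
absorption of small sets across scales \cite{BS}. We do not know whether
Theorem~A holds in higher dimension, and we make no claim about complete
boundedness.

Section~1 fixes notation and treats smooth symbols. Section~2 develops the
geometry of walls, and Section~3 proves Theorem~B. Section~4 constructs walls
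and uses only Definition~\ref{def:wall} from Sections~2 and~3. Section~5 proves
Theorem~A and gives examples.

\section{Notation and smooth multipliers}

Fix a word metric $d$ on the hyperbolic group $\Gamma$ and put $|g|=d(e,g)$.
Write
\[
 (g|h)_o=\tfrac12\big(d(o,g)+d(o,h)-d(g,h)\big),\qquad (g|h)=(g|h)_e .
\]
Fix an integer $\delta\geq1$ such that geodesic triangles are $\delta$-slim
and $(f|h)_o\geq\min\{(f|g)_o,(g|h)_o\}-\delta$. The word \emph{near} means
within distance $O(1)$. We use freely the thinness of geodesic polygons and
the relation $(g|h)_o=d(o,[g,h])+O(\delta)$; see \cite{GH}. We also use the
\emph{chain lemma}: if $(g_{n-1}|g_{n+1})_{g_n}\leq L$ and
$d(g_n,g_{n+1})>2L+3\delta$ for all $n$, then $d(g_0,g_n)\geq n$ and
$(g_a|g_c)_{g_b}\leq L+2\delta$ for $a<b<c$.

The compact space $\overline\Gamma$ has a metric $\rho$ with
$\rho(g,h)\asymp e^{-\alpha(g|h)}$ for distinct $g,h\in\Gamma$ and some
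$\alpha>0$. The words Lipschitz and H\"older refer to $\rho$. Left translations
are Lipschitz. For a function $\psi$ on $\Gamma$ and a kernel $K$ on
$\Gamma\times\Gamma$, put
\[
 \psi_u(w)=\psi(u^{-1}w),\qquad K_u(v,w)=K(u^{-1}v,u^{-1}w).
\]
The entrywise product of kernels is denoted by $\circ$.

A \emph{polynomial} is a finite sum $x=\sum_gx(g)\otimes\lambda_g$ with
rectangular matrix coefficients. We identify it with the invariant kernel
$x(v,w)=x(v^{-1}w)$. Norms are taken for the trace $\tau$ obtained from the
unnormalized matrix trace and the canonical trace of $\Gamma$. Constants never
depend on the sizes of the matrices. For $p\geq2$ set
$\|x\|_{(p)}=\max\{\|x\|_2,\|x\|_p\}$. Then, for $q\geq2$,
\[
 \|xy^*\|_{(q)}\leq\|x\|_{(2q)}\|y\|_{(2q)},\qquad
 \|x\|_{(2q)}^2\leq\|x\|_2^2+\|xx^*\|_{(q)} .
\]
The rapid decay theorem \cite{dlH} states that
$\|f\|_\infty^2\lesssim\sum_g(1+|g|)^4|f(g)|^2$ for scalar $f$. Apply it to
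$f=\sum_g\|x(g)\|_2\lambda_g$. Since $\|x\|_\infty\leq\|f\|_\infty$, we get
\begin{equation}\label{eq:RD}
 \|x\|_{(q)}^2\lesssim\sum_g(1+|g|)^4\|x(g)\|_2^2 .
\end{equation}

Let $\psi$ take real values, or values in the finitely supported real column
vectors of $\ell_2$. Put
$T_\psi x=\sum_g\psi(g)\otimes x(g)\otimes\lambda_g$ and
$T_\psi^\circ x=(T_\psi x^*)^*$. For an invariant function $\omega$ on
$\Gamma^3$, put
\[
 \cB_\omega(x)(v,v')=\sum_w\omega(v,v',w)\otimes x(v,w)x(v',w)^* .
\]
The \emph{Cotlar defect} of $\psi$ is
\[
 \Delta_\psi(v,v',w)=\big(\psi_v(w)-\psi_v(v')\big)
                     \big(\psi_{v'}(w)-\psi_{v'}(v)\big)^* .
\]
Expanding it gives, with $T=T_\psi$,
\begin{equation}\label{eq:cotlar}
 Tx(Tx)^*=T\big(x(Tx)^*\big)+T^\circ\big((Tx)x^*\big)-TT^\circ(xx^*)
          +\cB_{\Delta_\psi}(x).
\end{equation}

\begin{lemma}[Smooth cutoffs]\label{lem:smooth}
Let $\psi$ be H\"older and $q\in\{2,4,8,\dots\}$. Then
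$\|\cB_{\Delta_\psi}(x)\|_{(q)}\lesssim\|x\|_2^2$ and
$\|T_\psi x\|_{(q)}\lesssim\|x\|_{(q)}$.
\end{lemma}

\begin{proof}
Since $(w|v')_v+(w|v)_{v'}=d(v,v')$, we have
$\|\Delta_\psi(v,v',w)\|_2\lesssim e^{-\beta d(v,v')}$ for some $\beta>0$.
With $f$ as above, the $g$-th coefficient of $\cB_{\Delta_\psi}(x)$ therefore
has norm $\lesssim e^{-\beta|g|}(ff^*)(g)$. The dual form of rapid decay gives
\[
 \sum_g(1+|g|)^{-4}(ff^*)(g)^2\lesssim\|ff^*\|_1^2=\|x\|_2^4 ,
\]
so the first estimate follows from \eqref{eq:RD}. The second is clear for
$q=2$. If it holds for $q$, then \eqref{eq:cotlar} gives
$\|Tx\|_{(2q)}^2\lesssim\|x\|_{(2q)}\|Tx\|_{(2q)}+\|x\|_{(2q)}^2$, which
proves it for $2q$.
\end{proof}

Now let $K$ be a finitely supported matrix-valued kernel. It defines two
polynomials,
\[
 \Phi(K)=\sum_{u\in\Gamma}K_u,\qquad
 K^c=\sum_w\big(K(v,w)\big)_{v}\otimes\lambda_w ,
\]
where the coefficients of $K^c$ are columns indexed by $v$. One has
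$(K^c)^*K^c=\Phi(K^*K)$ and $\tau(y\Phi(K))=\Tr(yK)$ for invariant $y$. The
column and row square function norms are
\[
 \|K\|_{c,p}=\|K^c\|_{(p)},\qquad \|K\|_{r,p}=\|K^*\|_{c,p},\qquad
 \|K\|_{rc,p}=\max\{\|K\|_{c,p},\|K\|_{r,p}\}.
\]
They are unchanged by $K\mapsto K_u$. For $p=2$ they are the Hilbert--Schmidt
norm.

\begin{lemma}[Module properties]\label{lem:module}
Let $q\geq2$.
\begin{enumerate}
\item If $\psi$ is real and $T_\psi$ is bounded for $\|\cdot\|_{(q)}$, then
multiplication of $K(v,w)$ by $\psi(v)$ or by $\psi(w)$ is bounded for each of
$\|\cdot\|_{c,q}$ and $\|\cdot\|_{r,q}$.
\item For every polynomial $y$,
$\|Ky^*\|_{rc,q}\leq\|K\|_{rc,2q}\|y\|_{(2q)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $K^c$, the first operation is left multiplication by a bounded diagonal
matrix, and the second is $T_\psi$. Take adjoints for the row norm.

(ii) The column estimate follows from $(Ky^*)^c=K^cy^*$, and this settles
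$q=2$. Let $q>2$, and let $s,t$ be conjugate to $q/2,q$, respectively. By
duality, taking $b=y^*y$, it suffices to show that
$\Tr(aKbK^*)\leq\|K\|_{rc,2q}^2$ for positive invariant operators with
$\|a\|_s,\|b\|_q\leq1$. We may assume that $a,b$ are invertible. Consider
\[
 F(z)=\Tr\big(a^{sz/t}Kb^{q(1-z)/t}K^*\big).
\]
For $\operatorname{Re}z=1$, Cauchy--Schwarz gives
$|F(z)|\leq\Tr(a^{s/t}KK^*)\leq\|\Phi(KK^*)\|_q$. For $\operatorname{Re}z=0$
it gives $|F(z)|\leq\|\Phi(K^*K)\|_q$. Apply the three lines theorem at
$z=t/s$, where both exponents equal one.
\end{proof}

\section{Geometry of one-way walls}

Let $W\subset\Gamma$ be quasiconvex, with $e\in W$. We regard $vW$ as directed
away from $v$. Put
\[
 \Sigma_r=\{v\in\Gamma:d(e,vW)\leq r\}.
\]
A pair $(a,b)$ is \emph{$r$-forward} if, for some $v$, the three numbers
$d(a,vW)$, $d(b,vW)$, $(v|b)_a$ are at most $r$.

\begin{definition}\label{def:wall}
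A function $m$ on $\Gamma$ is \emph{carried by $W$} if:
\begin{enumerate}[label=\textup{(W\arabic*)}]
\item the edges of the Cayley graph across which $m$ changes value lie within
a bounded distance of $W$;
\item for every $r$ there is $L$ such that $m_v(w)=m_{v'}(w)$ whenever
$v,v'\in\Sigma_r$, $(v|v')\geq L$, and $(v|w)\leq r$.
\end{enumerate}
We call $W$ a \emph{one-way wall} if $\one_W$ is carried by $W$ and:
\begin{enumerate}[label=\textup{(W\arabic*)},start=3]
\item for every $r$ there is $L$ such that $(a|c)_b\leq L$ whenever $(a,b)$ and
$(b,c)$ are $r$-forward.
\end{enumerate}
\end{definition}

In particular, $d(a,b)\leq L$ if both $(a,b)$ and $(b,a)$ are $r$-forward.
In Sections~2 and~3, $W$ is a one-way wall and $m:\Gamma\to\{-1,1\}$ is carried
by $W$. Constants may depend on $W$, $m$, and parameters already fixed.

A \emph{cell} is a subset $Q$ of some $\Sigma_r$ at positive $\rho$-distance
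from $\Sigma_r\setminus Q$.

\begin{lemma}[Cells]\label{lem:cells}
Cells are stable under left translations, finite unions, intersections, and
differences. Every cell is a finite disjoint union of cells of arbitrarily
small $\rho$-diameter.
\end{lemma}

\begin{proof}
Put $\pi_n(v)=\{z\in vW:|z|\leq n\}$. By (W2), the fibres of $\pi_n$ in any
$\Sigma_{r'}$ are cells. For $r'\geq r+|g|$, the set $g\Sigma_r$ is a union of
fibres of $\pi_{r'}$ in $\Sigma_{r'}$. This gives the first assertion.

Let $n$ be large, and suppose that $v,v'\in\Sigma_r$ satisfy
$\pi_{2n}(v)=\pi_{2n}(v')$ and $(v|v')<n\leq|v'|$. Take $a,b\in[e,v']$ with
$|a|=\lfloor(v|v')\rfloor$ and $|b|=n$. Both points are near $v'W$ by
quasiconvexity, and hence near $vW$. The pair $(a,b)$ is forward by means of
$v$, and $(b,a)$ is forward by means of $v'$. By (W3), $(v|v')\geq n-O(1)$,
uniformly in $n$. So the fibres of $\pi_{2n}$ are small once finitely many
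singletons, which are cells, have been split off.
\end{proof}

We say that $u$ is an \emph{$r$-exit} of $(v,w)$ if
\[
 d(u,vW)\leq r\qquad\text{and}\qquad (z|w)_u\leq r\quad\text{for all }z\in vW.
\]
By quasiconvexity there is $r_0$ such that a point of $vW$ nearest to $w$ is
always an $r_0$-exit. Two $r$-exits $u,u'$ of the same pair satisfy
$d(u,u')=(u'|w)_u+(u|w)_{u'}\leq4r$. An \emph{$r$-collision} of $v$ and $v'$ is
a point which is an $r$-exit of both $(v,v')$ and $(v',v)$.

An \emph{exit kernel} is a finite sum of kernels
$(\one_Q\otimes\psi)(v,w)=\one_Q(v)\psi(w)$, where $Q$ is a cell, $\psi$ is
real and Lipschitz, and, for some $r$, the point $e$ is an $r$-exit of every
pair in $Q\times\{\psi\neq0\}$. By hyperbolicity, the last condition persists,
with $r+\delta$, on a small $\rho$-neighbourhood of $\{\psi\neq0\}$. Exit
kernels form a translation-invariant algebra.

\begin{lemma}[Partition of unity]\label{lem:unity}
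There are a finite partition of $\Sigma_0$ into cells $Q_j$ and an exit kernel
$\theta=\sum_j\one_{Q_j}\otimes\eta_j$ such that $\sum_{u\in\Gamma}\theta_u^2=1$.
Moreover, if $k$ is an exit kernel, so is $m_v(w)k(v,w)$.
\end{lemma}

\begin{proof}
Partition $\Sigma_0$ into very small cells $Q_j$. Suppose that $v,v'\in Q_j$
and that $e$ is an $r_0$-exit of $(v,w)$. Let $z\in v'W$. If
$(v|z)\leq r_0+\delta$, then $z\in vW$ by (W2), so $(z|w)\leq r_0$. Otherwise
$(v|w)\leq r_0$ gives $(z|w)\leq r_0+\delta$. Thus $e$ is an
$(r_0+\delta)$-exit of $(v',w)$. Hence there is an exit kernel
$\phi=\sum_j\one_{Q_j}\otimes\phi^j$ which equals $1$ whenever $v\in\Sigma_0$
and $e$ is an $r_0$-exit of $(v,w)$. Then $\sum_u\phi_u^2\geq1$, and on the
support of $\phi$ only a fixed finite set of $u$ contributes to this sum.
After refining the partition, $\theta=\phi\,(\sum_u\phi_u^2)^{-1/2}$ has the
required form.

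For the second assertion take $k=\one_Q\otimes\psi$. By (W2), after splitting
$Q$, the function $m_v\psi$ does not depend on $v\in Q$. Suppose that
$\psi(w)\neq0$ and $m_v(w)\neq m_v(w')$. By (W1), $[w,w']$ contains a point $z$
near $vW$, and $(w|w')\leq(w|z)=O(1)$. So $\rho(w,w')$ is bounded below, and
$m_v\psi$ is Lipschitz.
\end{proof}

Fix $\theta$, and define
\[
 \xi_n=\sum_{|u|\leq n}\theta_u^2,\qquad
 \Omega(v,v',w)=\sum_{u,j}\one_{uQ_j}(v)\one_{uQ_j}(v')\,\eta_j(u^{-1}w)^2 .
\]

\begin{lemma}[Localization at collisions]\label{lem:collision}
There are $s,n$ such that the kernel
$\kappa(v,v')=\theta(v,v')^2\,\xi_s(v',v)$ has the following properties.
\begin{enumerate}
\item If $\Omega(v,v',w)\neq0$ or $\Delta_m(v,v',w)\neq0$, then
$\sum_u\kappa_u(v,v')=1$.
\item If $\kappa(v,v')\neq0$, $\xi_n(v,w)\neq1$, and $\xi_n(v',w)\neq1$, then
\[
 \Omega(v,v',w)=m_v(w)m_{v'}(w)=1 .
\]
\end{enumerate}
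For some $r$, the point $e$ is an $r$-collision of every pair in the support of
$\kappa$.
\end{lemma}

\begin{proof}
The last assertion is immediate once $s$ is fixed.

(i) There is a point $a$ near each of $vW$, $v'W$, and $[v,v']$. Indeed, if
$\Omega\neq0$, take $z\in vW\cap v'W$ and let $a$ be a centre of the triangle
$(v,v',z)$. If $\Delta_m\neq0$, then $[v',w]$ passes near $vW$ and $[v,w]$
passes near $v'W$, so a centre of $(v,v',w)$ will do. If
$\theta_u(v,v')\neq0$, then $(a|v')_u=O(1)$. Thus $u$ is near $[a,v']$, and
hence near $v'W$. Both $(a,u)$ and $(u,a)$ are therefore forward, so
$d(a,u)=O(1)$. The same holds when $\theta_u(v',v)\neq0$. Assertion (i) follows
for large $s$.

(ii) The constants in this paragraph do not depend on $n$. There are $u\in vW$
and $u'\in v'W$ of length greater than $n$ with $\theta_u(v,w)\neq0$ and
$\theta_{u'}(v',w)\neq0$. Since $e$ is near both walls, $u$ and $u'$ are near
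$[e,w]$. Since $e$ is a collision, $(u'|v)$ and $(u|v')$ are $O(1)$. For large
$n$ it follows that $[v,w]$ and $[v',w]$ both pass near $e$. By symmetry assume
$|u|\leq|u'|$. Then $u$ is near $[e,u']$, hence near $v'W$, and
\[
 (v|v')_u\geq n-O(1),\qquad (v|w)_u=O(1).
\]
For large $n$, (W2) translated to $u$ gives $m_v(w)=m_{v'}(w)$. Every $z$ with
$\theta_z(v,w)\neq0$ is near $u$. Hence $z^{-1}v$ and $z^{-1}v'$ are very close
points of a fixed $\Sigma_{r'}$, and they belong to the same cell $Q_j$.
Therefore $\Omega(v,v',w)=\sum_z\theta_z(v,w)^2=1$.
\end{proof}

\begin{lemma}[Closed polygons]\label{lem:polygon}
For all $r$ and $q\geq2$ there is $M$ with the following property. If
$v_0,\dots,v_q=v_0$ are points of $\Gamma$ and $u_i$ is an $r$-collision of
$v_{i-1}$ and $v_i$, then $d(u_i,u_j)\leq M$ for some $i\neq j$.
\end{lemma}

\begin{proof}
The point $u_i$ is near the side $[v_{i-1},v_i]$. It is therefore near another
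side $[v_{j-1},v_j]$, where $j=j(i)\neq i$. Then $u_i$ is near $[a,u_j]$ for
$a=v_{j-1}$ or $a=v_j$, so $(u_i,u_j)$ is $O(1)$-forward. Iterating
$i\mapsto j(i)$ gives an infinite sequence in a finite set whose consecutive
pairs are forward. If all the distances $d(u_i,u_j)$ were large, (W3) and the
chain lemma would force this sequence to be unbounded.
\end{proof}

\section{\texorpdfstring{$L^p$}{Lp}-boundedness}

We use the following theorem of Pisier \cite{Pi}. Let $q$ be an even integer,
and let $(y_i)$ be a finite family in a tracial von Neumann algebra such that
$\tau(y_{i_1}^*y_{i_2}\cdots y_{i_{q-1}}^*y_{i_q})=0$ whenever the indices are
distinct. Then
\begin{equation}\label{eq:pisier}
 \Big\|\sum_iy_i\Big\|_q^2\leq C_q\max\Big\{\Big\|\sum_iy_i^*y_i\Big\|_{q/2},
 \Big\|\sum_iy_iy_i^*\Big\|_{q/2}\Big\}.
\end{equation}

\begin{lemma}[Summing over collisions]\label{lem:sum}
Fix $r$ and an even integer $q$. If $Z$ is finitely supported on pairs having
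$e$ as an $r$-collision, then $\|\Phi(Z)\|_{(q)}\lesssim\|Z\|_{rc,q}$.
\end{lemma}

\begin{proof}
It suffices to estimate $\|\Phi(Z)\|_q$, since $q=2$ is allowed. Give the points
of $\Gamma$ independent uniform labels in $[0,1]$ and independent uniform
colours in $\{1,\dots,N\}$. With $M$ as in Lemma~\ref{lem:polygon}, let $J$ be
the set of points whose label exceeds all other labels within distance $M$.
Put
\[
 y_i=\sum_{u\in J\text{ of colour }i}Z_u .
\]
These equivariant random kernels are matrices over the crossed product of the
Bernoulli action, whose trace is $y\mapsto\mathbb E\Tr y(e,e)$. Distinct
points of $J$ are more than $M$ apart, so Lemma~\ref{lem:polygon} shows that
\eqref{eq:pisier} applies.

The difference between $\sum_iy_i^*y_i$ and $\sum_{u\in J}Z_u^*Z_u$ has its
Fourier coefficients supported in a fixed finite set. They are uniformly
bounded and vanish with probability $1-O(1/N)$. Hence the difference tends to
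zero in $L^{q/2}$ as $N\to\infty$. Also
$\sum_{u\in J}Z_u^*Z_u\leq\Phi(Z^*Z)$. The same argument applies to rows, so
$\|\sum_{u\in J}Z_u\|_q\lesssim\|Z\|_{rc,q}$. Finally, $\mathbb E$ is a
conditional expectation and
$\mathbb E\sum_{u\in J}Z_u=\mathbb P(e\in J)\,\Phi(Z)$.
\end{proof}

\begin{theorem}[Wall multiplier theorem]\label{thm:wall}
If $m:\Gamma\to\{-1,1\}$ is carried by a one-way wall $W$, then $T_m$ is
bounded on $L^p(\widehat\Gamma)$ for every $1<p<\infty$.
\end{theorem}

\begin{proof}
By interpolation and duality, it is enough to prove that
\begin{equation}\label{eq:induction}
 \|T_mx\|_{(q)}\lesssim\|x\|_{(q)},\qquad
 \|k\circ x\|_{rc,q}\lesssim\|x\|_{(q)}
\end{equation}
for $q=2,4,8,\dots$, all sign symbols $m$ carried by $W$, and all exit kernels
$k$. If $k(v,vg)\neq0$, then $v^{-1}$ is an exit of $(e,g)$. So each $g$ admits
boundedly many such $v$. Thus $k\circ x$ is finitely supported, and
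\eqref{eq:induction} holds for $q=2$.

Assume \eqref{eq:induction} for $q$. Put
$K^j=(\one_{Q_j}\otimes\eta_j)\circ x$ and
\[
 \mathbf a=\|x\|_{(2q)},\quad \mathbf t=\|T_mx\|_{(2q)},\quad
 \mathbf c=\max_j\|K^j\|_{c,2q},\quad \mathbf r=\max_j\|K^j\|_{r,2q}.
\]
Every exit kernel satisfies $k=k\xi_l$ for large $l$. On each $uQ_j$, the
indicator of a cell agrees with a Lipschitz function. Hence $k\circ x$ is a
finite sum of translates of the $K^j$ multiplied by Lipschitz functions of $v$
and of $w$. Lemmas~\ref{lem:smooth} and~\ref{lem:module} give
\begin{equation}\label{eq:domination}
 \|k\circ x\|_{c,2q}\lesssim\mathbf c,\qquad
 \|k\circ x\|_{r,2q}\lesssim\mathbf r .
\end{equation}
It remains to show that $\mathbf c,\mathbf r,\mathbf t\lesssim\mathbf a$.

\smallskip\noindent\emph{Step 1: the column square function.}
Fix $j$ and write $Q=Q_j$, $\psi=\eta_j$. Choose a Lipschitz $\chi$, equal to
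$1$ on a uniform $\rho$-neighbourhood of $\{\psi\neq0\}$, such that
$\one_Q\otimes\chi$ is an exit kernel. Then
\begin{equation}\label{eq:thick}
 \psi_u(u')\big(1-\chi_u(w)\big)\neq0\quad\Longrightarrow\quad(u'|w)_u=O(1).
\end{equation}
Put $C_\psi x=((\one_Q\otimes\psi)\circ x)^c$, and define $C_\chi$ similarly.
Both operators are bounded for $\|\cdot\|_{(q)}$ by \eqref{eq:induction}.
The kernel of $C_\psi x$ is
\[
 (C_\psi x)(u,w)=\psi_u(w)\big(x(ub,w)\big)_{b\in Q}.
\]
The first variable is now the exit $u$, and we apply Cotlar's expansion in this
variable. The $(b,b')$ block of $G=C_\psi x(C_\psi x)^*$ at $(u,u')$ is
\[
 \sum_w\psi_u(w)\psi_{u'}(w)\,x(ub,w)x(u'b',w)^* .
\]
Write
\[
 \psi_u(w)\psi_{u'}(w)=\psi_u(u')\psi_{u'}(w)+\psi_u(w)\psi_{u'}(u)
 -\psi_u(u')\psi_{u'}(u)+\Delta_\psi(u,u',w),
\]
and split the last term into four using $\chi_u(w)$, $1-\chi_u(w)$,
$\chi_{u'}(w)$, and $1-\chi_{u'}(w)$.

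Suppose that $d(u,u')$ exceeds a large constant. The part containing
$(1-\chi_u)(1-\chi_{u'})$ vanishes by \eqref{eq:thick}, because
$(u'|w)_u+(u|w)_{u'}=d(u,u')$. If $\psi_u(u')\psi_{u'}(u)\neq0$ and $b\in Q$,
then $u$ is an exit of $(ub,u')$. Hence $(ub|u)_{u'}\geq d(u,u')-O(1)$, and so
$\chi_{u'}(ub)=1$. Consequently, outside a fixed finite set of Fourier
coefficients,
\begin{equation}\label{eq:G}
 G=G_1+G_1^*-T_\psi^\circ C_\psi\big((C_\chi(xx^*))^*\big)
   +\cB_{\Delta_\psi}(C_\chi x)+H+H^* .
\end{equation}
Here $G_1=C_\psi(x(C_\psi x)^*)$, and
\begin{gather*}
 H(u,e)_{b,b'}=\sum_w\Theta^u(w)\chi(w)\,x(ub,w)x(b',w)^*,\\
 \Theta^u(w)=-\psi_u(e)\big(1-\chi_u(w)\big)\big(\psi(w)-\psi(u)\big).
\end{gather*}
The first four terms of \eqref{eq:G} have $(q)$-norm
$\lesssim\mathbf a\mathbf c+\mathbf a^2$, by \eqref{eq:induction} and
Lemma~\ref{lem:smooth}.

To estimate $H$, suppose that $\Theta^u(w)\neq0$. By \eqref{eq:thick}, $u$ is
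near $[e,w]$. Thus there are $O(1)$ such $u$ of each length, and
$|\psi(w)-\psi(u)|\lesssim e^{-\alpha|u|}$. The Lipschitz constant of $\chi_u$
is $O(e^{\alpha|u|})$. The product rule and the size bound together give
\[
 |\Theta^u(w)-\Theta^u(w')|\lesssim e^{-\alpha\max\{|u|,(w|w')\}} .
\]
Hence $\Theta(w)=((1+|u|)^2\Theta^u(w))_{u\in\Gamma}$ is a H\"older function
with values in $\ell_2$. The rows of $H(u,e)$ indexed by $b$ are distinct
Fourier coefficients of $x(T_{\Theta^u}C_\chi x)^*$. By \eqref{eq:RD},
Lemma~\ref{lem:smooth}, and \eqref{eq:domination},
\[
 \|H\|_{(q)}\lesssim\|x(T_\Theta C_\chi x)^*\|_2
 \lesssim\|x\|_4\|C_\chi x\|_{(4)}\lesssim\mathbf a\mathbf c .
\]
Each exceptional coefficient of $G$ has norm at most
$\|C_\psi x\|_2^2\lesssim\mathbf a^2$. Removing finitely many coefficients is
bounded for $\|\cdot\|_{(q)}$ by \eqref{eq:RD}. We obtain
$\mathbf c^2\lesssim\mathbf a\mathbf c+\mathbf a^2$, and hence
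$\mathbf c\lesssim\mathbf a$.

\smallskip\noindent\emph{Step 2: cutoffs at a collision.}
Apply \eqref{eq:induction} to $2\one_W-1$ and take adjoints. This shows that
$T_{\one_{W^{-1}}}$ is bounded for $\|\cdot\|_{(q)}$. Each $\Sigma_r$ is a
finite union of left translates of $W^{-1}$, and the indicator of a cell is
$\one_{\Sigma_r}$ times a Lipschitz function. So Lemma~\ref{lem:module}(i)
applies at exponent $q$ to indicators of cells. From the definition of
$\kappa$ and \eqref{eq:induction},
\begin{equation}\label{eq:kappa}
 \|\kappa\circ Z\|_{rc,q}\lesssim\|Z\|_{rc,q},\qquad
 \|\kappa\circ z\|_{rc,q}\lesssim\|z\|_{(q)}
\end{equation}
for finitely supported kernels $Z$ and polynomials $z$.

Let $\cK$ be the span of the functions $\one_Q(v')k(v,w)$, with $Q$ a cell and
$k$ an exit kernel. Let $\cK'$ be obtained by exchanging $v$ and $v'$. The space
$\cK$ is stable under multiplication by $m_v(w)$, by Lemma~\ref{lem:unity}. It
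is also stable under multiplication by $\Omega$, since only finitely many
terms of $\Omega$ are nonzero on the support of $k(v,w)$. On the support of
$\kappa$, the function
\[
 \zeta=1-\big(1-\xi_n(v,w)\big)\big(1-\xi_n(v',w)\big)
\]
agrees with an element of $\cK+\cK'$. By Lemma~\ref{lem:collision}(ii), we have
$\omega=1+(\omega-1)\zeta$ there, both for $\omega=\Omega$ and for
$\omega=m_v(w)m_{v'}(w)$. Hence, on the support of $\kappa$,
\begin{equation}\label{eq:structure}
 \Omega\in1+\cK+\cK',\qquad
 m_v(w)m_{v'}(w)\in1+\cK+\cK'+m_{v'}(w)\cK+m_v(w)\cK' .
\end{equation}
Sum these functions against $x(v,w)x(v',w)^*$. The constant gives $xx^*$. Up to
adjoints and indicators of cells, every other term gives $(k\circ x)y^*$, with
$y=x$ or $y=T_mx$. Only $y=x$ occurs for $\Omega$. By
Lemma~\ref{lem:module}(ii) and \eqref{eq:domination},
\begin{equation}\label{eq:holder}
 \|(k\circ x)y^*\|_{rc,q}\lesssim(\mathbf c+\mathbf r)\|y\|_{(2q)} .
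\end{equation}

\smallskip\noindent\emph{Step 3: the row square function.}
By Lemma~\ref{lem:collision}(i),
\[
 \sum_j\Phi\big(K^j(K^j)^*\big)=\cB_\Omega(x)=\Phi\big(\kappa\circ\cB_\Omega(x)\big).
\]
Lemma~\ref{lem:sum} and \eqref{eq:kappa}--\eqref{eq:holder} give
$\mathbf r^2\lesssim\mathbf a^2+(\mathbf c+\mathbf r)\mathbf a$. Hence
$\mathbf r\lesssim\mathbf a$.

\smallskip\noindent\emph{Step 4: the multiplier.}
By \eqref{eq:cotlar} and \eqref{eq:induction},
$T_mx(T_mx)^*=z+\cB_{\Delta_m}(x)$, where
$\|z\|_{(q)}\lesssim\mathbf a(\mathbf a+\mathbf t)$. By
Lemma~\ref{lem:collision}(i),
\[
 \cB_{\Delta_m}(x)=\Phi\big(\kappa\circ(T_mx(T_mx)^*)-\kappa\circ z\big).
\]
The same estimates as in Step~3 now give
$\mathbf t^2\lesssim(\mathbf a+\mathbf c+\mathbf r)(\mathbf a+\mathbf t)$.
Hence $\mathbf t\lesssim\mathbf a$, which completes the induction.
\end{proof}

\section{Construction of one-way walls}

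In this section $\Gamma$ is torsion-free and $\dim\partial\Gamma\leq1$. Fix
finitely many compact sets $F_j$ and open sets $O_j\supset F_j$ in
$\overline\Gamma$. We assume that the interiors of the $F_j$ cover
$\partial\Gamma$, and that each $O_j$ is so small that $(g|h)>3\delta$ for all
$g,h\in O_j\cap\Gamma$. \emph{Throughout this section, $O(1)$ depends only on
these sets and on the Cayley graph.} There is an integer $c$ such that every
$g$ with $|g|\geq c$ has an index $j(g)$ with
$\{h:(g|h)\geq c\}\subset F_{j(g)}$.

A family of \emph{bricks} is a family of sets $U_j\subset\Gamma$ with
$F_j\cap\Gamma\subset U_j\subset O_j$. It is \emph{strict} if
$\overline{U_j}\subset O_j$ and $\overline{\Gamma\setminus U_j}$ misses $F_j$.
Our goal is the following.

\begin{proposition}\label{prop:bricks}
There are bricks $(E_j)$ such that each $\one_{E_j}$ is carried by a one-way
wall.
\end{proposition}

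\subsection{General position and threads}

Let $\rim E$ be the set of endpoints of edges joining $E$ to its complement.
Bricks $(U_j)$ are \emph{$(R,t)$-separated} if $(a|gb)\leq t$ whenever
$a\in\rim U_i$, $b\in\rim U_j$, $|g|\leq R$, and $(g,j)\neq(e,i)$. The next lemma
is the only place where the dimension and the absence of torsion are used.

\begin{lemma}[General position]\label{lem:general}
For every $R$ there are strict bricks which are $(R,t)$-separated for some $t$.
\end{lemma}

\begin{proof}
We use the sum and separation theorems of dimension theory
\cite[\S1.5]{En}. The space $\overline\Gamma$ has dimension at most one. Hence
between a compact set and any open neighbourhood of it we can fit an open set,
together with its closure, whose boundary has dimension at most zero and
misses a prescribed closed set of dimension at most zero.

Choose such a set $V_j$ between $F_j$ and $O_j$, with boundary missing the
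finitely many fixed points of the elements $g$ with $0<|g|\leq R$. Cover its
boundary by finitely many compact sets $F_{jk}$ having open neighbourhoods
$O_{jk}\subset O_j$ with $gO_{jk}\cap O_{jk}=\varnothing$ for these $g$. Choose
sets $V_{jk}$ between $F_{jk}$ and $O_{jk}$, one after another. Require each
new boundary to miss the translates, by elements of length at most $R$, of the
boundaries of all earlier $V_{j'k'}$. Put
$U_j=\Gamma\cap(V_j\cup\bigcup_kV_{jk})$. The limit set of $\rim U_j$ lies in
$\bigcup_k\partial V_{jk}$. So $\rim U_i$ and $g\rim U_j$ have disjoint limit
sets in each of the finitely many required cases.
\end{proof}

Let $E\subset\Gamma$ and let $D$ be a large integer. For each $g\in\rim E$ with
$|g|>D+c$, choose $z$ of length $D$ on a geodesic $[e,g]$, and put
$j=j(z^{-1}g)$. Let $Y(E,D)$ be the finite set of pairs $(z,j)$ obtained. Since
$(z^{-1}|z^{-1}g)=0$,
\begin{equation}\label{eq:cover}
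 g\text{ and its neighbours lie in }zF_j,\qquad
 (z^{-1}|h)\leq\delta\quad(h\in O_j\cap\Gamma).
\end{equation}
The \emph{rounding} of $E$ at depth $D$ by bricks $(U_j)$ is
$E^+=E\cup\bigcup_{(z,j)\in Y(E,D)}zU_j$. It lies within $\rho$-distance
$O(e^{-\alpha D})$ of $E$, and \eqref{eq:cover} gives
\begin{equation}\label{eq:rim}
 \rim E^+\subset\{g\in\rim E:|g|\leq D+c\}\cup
 \bigcup_{(z,j)\in Y(E,D)}z\rim U_j .
\end{equation}

Now let $(U_j)$ be strict and $(R,t)$-separated, where $R$ is at least a
sufficiently large constant $R_0=O(1)$. Let $D$ be sufficiently large in terms
of $R$, $t$, and the distances from $U_j$ to $\overline\Gamma\setminus O_j$ and
from $\Gamma\setminus U_j$ to $F_j$. Put $Y_i=Y(U_i,D)$. By strictness,
\begin{equation}\label{eq:strict}
 \{h:(h|z)\geq D/3\}\subset O_i\setminus F_i\qquad\text{for }(z,j)\in Y_i .
\end{equation}
A \emph{thread} is a finite sequence of \emph{vertices} $(g_n,j_n)$ with
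$(g_n^{-1}g_{n+1},j_{n+1})\in Y_{j_n}$. By \eqref{eq:cover}, \eqref{eq:strict},
and the chain lemma, the points $g_n$ lie, in order, near any geodesic joining
the ends of the thread. We call such a segment a geodesic of the thread.

Let $E_i$ be the union of the sets $gU_j$, over all vertices $(g,j)$ of threads
starting at $(e,i)$. Induction on the length of a thread gives
$E_i\subset O_i$. So the $E_i$ are bricks, and
\begin{equation}\label{eq:selfsimilar}
 E_i=U_i\cup\bigcup_{(z,j)\in Y_i}zE_j .
\end{equation}
We may iterate \eqref{eq:rim}, since each step decreases word length by
\eqref{eq:cover}. Thus every $y\in\rim E_i$ has a thread
$(g_n,j_n)_{0\leq n\leq k}$ from $(e,i)$ with
\begin{equation}\label{eq:thread}
 y\in g_n\rim E_{j_n}\quad(0\leq n\leq k),\qquad d(y,g_k)\leq D+c .
\end{equation}

Suppose that $h$ follows $(g,i)$ in a thread, and that $h'$ either follows
$(g',j)$ in a thread or lies in $g'\rim E_j$. Separation, together with
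\eqref{eq:rim} in the second case, gives
\begin{equation}\label{eq:rigid}
 d(g,g')\leq R,\quad (h|h')_g\geq D/4\quad\Longrightarrow\quad(g,i)=(g',j).
\end{equation}
This implies \emph{uniqueness of threads}. If two threads start at the same
vertex and their geodesics fellow travel for length $(n+2)D$, then they agree
for $n$ steps. Indeed, the next points are at the same distance $D$ along a
common segment, hence within $R_0$ of each other, and \eqref{eq:rigid} applies
inductively. The same argument works backwards for two threads ending at the
same element of $\Gamma$.

\subsection{Two incompatible families of bricks}

Carry out this construction once, starting from Lemma~\ref{lem:general} with
$R=R_0$. Call the resulting self-similar bricks $(I_j)$. Let $\Lambda$ be the
symmetric set of all $g^{-1}h$ with $g,h$ on a common thread, and put
$\Lambda_r=\{afb:f\in\Lambda,\ |a|,|b|\leq r\}$. By \eqref{eq:thread}, there is
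$r_1$ such that
\begin{equation}\label{eq:inside}
 a^{-1}b\in\Lambda_{r_1}\quad\text{whenever $a,b$ lie on a geodesic from $e$
 to }\rim I_j .
\end{equation}

Each $\overline{\Lambda_r}$ is totally disconnected. To see this, group the
distant endpoints of threads from $(e,i)$ according to the $n$-th vertex. By
uniqueness, these finitely many groups are at positive mutual $\rho$-distance.
Their diameters tend to zero as $n\to\infty$. The same holds for the starting
points of threads ending at $e$. Finally, right translations preserve limit
sets, and finite unions of compact totally disconnected sets are totally
disconnected.

\begin{lemma}[Avoidance]\label{lem:avoid}
For every $r$ there are $\ell$ and bricks $(V_j)$ such that no geodesic from $e$
to $\rim V_j$ contains points $a,b$ with $d(a,b)\geq\ell$ and
$a^{-1}b\in\Lambda_r$.
\end{lemma}

\begin{proof}
Call $b$ \emph{bad} if some geodesic $[e,b]$ contains a point $a$ with
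$d(a,b)\geq\ell$ and $a^{-1}b\in\Lambda_r$. Threads follow geodesics. Hence
there is $r'$, independent of $\ell$, such that $o^{-1}b\in\Lambda_{r'}$ for
all $o$ near such a segment $[a,b]$. Let $n_0=O(1)$ be large. By total
disconnectedness there is $n$ such that any sequence $f_0,\dots,f_k$ in
$\Lambda_{r'}$, $k\geq1$, with $(f_i|f_{i+1})\geq n$ has $(f_0|f_k)\geq n_0$. Put
$c_1=2\delta+1$ and $c_2=n+c_1+2\delta$, and take $\ell\geq3c_2$.

We first claim that bad points $b_0,\dots,b_k$ satisfy, for every integer $t$,
\begin{equation}\label{eq:onescale}
 t\leq|b_i|\leq t+2c_2,\quad(b_i|b_{i+1})\geq t-c_1\text{ for all }i
 \quad\Longrightarrow\quad(b_0|b_k)\geq t-c_2 .
\end{equation}
Take $o\in[e,b_0]$ with $|o|=t-c_2\geq0$. We prove
$(b_0|b_i)\geq|o|+\delta$ by induction on $i$. If this holds for the earlier
indices, then $(b_0|b_i)\geq|o|$. So $o$ is near the last $\ell$ steps of each
$[e,b_l]$ with $l\leq i$, and $o^{-1}b_l\in\Lambda_{r'}$. Since
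$(b_l|b_{l+1})_o\geq c_2-c_1\geq n$, we get $(b_0|b_i)_o\geq n_0$. Thus
$(b_0|b_i)\geq|o|+n_0-O(1)\geq|o|+\delta$.

The \emph{hole} of a bad point $b$ is $\{g:(g|b)\geq|b|-1\}$. Consider a finite
chain of holes, consecutive ones intersecting, whose centres have length at
least $t$. We claim that any $g,h$ in its union satisfy
\[
 (g|h)\geq t-c_2-2\delta .
\]
Use downward induction on $t$, for the subchains of a fixed chain. Call a hole
large if its centre has length less than $t+c_2+2\delta$. By induction, Gromov
products within a run of other holes are at least $t$. This suffices if there
is no large hole. Otherwise, successive large centres have product at least
$t-c_1$. Every point of the union also has product at least $t-c_1$ with some
large centre. The claim follows from \eqref{eq:onescale}.

Bad points have length at least $\ell$. So the $\rho$-diameters of all chains
tend to zero uniformly as $\ell\to\infty$. Let $V_j$ be the union of
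$F_j\cap\Gamma$ and all chains meeting it. For large $\ell$ we have
$V_j\subset O_j$. Every hole lies in $V_j$ or in its complement. If a geodesic
$[e,g]$ contains a bad point, then its hole contains $g$ and all neighbours of
$g$. Hence $g\notin\rim V_j$.
\end{proof}

We now run the thread construction a second time. We alternate the two
families of bricks, so that any long piece of a thread determines its
direction and the positions of its vertices.

\begin{lemma}[Recognizable threads]\label{lem:recognize}
The bricks $(U_j)$ and the depth $D$ can be chosen with the following property.
If a geodesic segment $\gamma$ of length $10D$ lies near geodesics of two
threads, then these threads traverse $\gamma$ in the same direction and share
a vertex near $\gamma$.
\end{lemma}

\begin{proof}
Choose $r$ so that $r-r_1$ exceeds the $O(1)$ constants below. Take $\ell$ and
$(V_j)$ from Lemma~\ref{lem:avoid}. Choose $R\geq R_0$ so that $R-\ell$ exceeds
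these constants, and take strict $(R,t)$-separated bricks from
Lemma~\ref{lem:general}. Choose $t_0$ large, and then $N$ much larger than
$t_0+\ell$. Round each of these bricks four times:
\[
 \text{at depth $t_0$ by $(V_j)$},\quad\text{at $N$ by $(I_j)$},\quad
 \text{at $2N$ by $(V_j)$},\quad\text{at $4N$ by $(I_j)$}.
\]
Call the result $(U_j)$, and put $D=10N$. By \eqref{eq:rim}, a new rim point
is either an original rim point or has Gromov product at least $t_0-O(1)$ with
one. Thus, for large $t_0$, the new bricks are $(R,t+2\delta)$-separated, and
they are strict uniformly in $N$. The thread construction therefore applies
for large $N$.

Parametrize one step of a thread by $[0,D]$, and apply \eqref{eq:rim} four
times. The portions $[N,2N]$ and $[4N,10N]$ lie near translates of geodesics
from $e$ to the rims of the $I_j$; call them of type $I$. Likewise $[t_0,N]$
and $[2N,4N]$ are of type $V$. By \eqref{eq:inside} and Lemma~\ref{lem:avoid},
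portions of different types overlap along $\gamma$ in length at most
$\ell+O(1)$. This holds in either direction, since $\Lambda$ is symmetric.

Identify $\gamma$ with an interval of $\mathbb R$. Up to $O(1)$ errors at their
endpoints, the type $I$ portions of either thread form the trace on $\gamma$
of an isometric copy of $NP$, where
\[
 P=\big([1,2]\cup[4,10]\big)+10\mathbb Z .
\]
The two copies agree on $\gamma$ outside a set of measure $O(t_0+\ell)$. The
only isometries preserving $P$ are the translations by $10\mathbb Z$. So, for
large $N$, the threads have the same direction, and their offset modulo $D$ is
less than $N/2$. The portion $[N,2N]$ has a portion of type $V$ of length
greater than $N/2$ on each side. Hence the offset is at most $\ell+O(1)$. We
find two vertices near the middle of $\gamma$ at distance at most $R$, and they
coincide by \eqref{eq:rigid}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bricks}]
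Use the threads of Lemma~\ref{lem:recognize} and the bricks $E_i$ they define.
We must discard the threads along which $\one_{E_i}$ is constant. For three
consecutive vertices $(g_0,j_0),(g_1,j_1),(g_2,j_2)$, put
\[
 S=\{w:(w|g_2)_{g_1}\geq D/2\}.
\]
By \eqref{eq:selfsimilar}, $g_0E_{j_0}=g_1E_{j_1}\cup X$, where $X$ is the
union of $g_0U_{j_0}$ and the sets $g'E_{j'}$ for the other successors $(g',j')$
of $(g_0,j_0)$.

We claim that $\one_X$ is constant on $S$. Let $y$ lie on a geodesic between
two points of $S$. It suffices to show that $y\notin\rim X$. We have
$(y|g_2)_{g_1}\geq D/3$. By \eqref{eq:strict} and \eqref{eq:cover},
$y\notin g_1F_{j_1}$, the point $g_1$ is near $[g_0,y]$, and $d(g_0,y)>D+c$.
If $y\in g'\rim E_{j'}$ for a successor $(g',j')$, then $g'$ is also near
$[g_0,y]$, so $d(g',g_1)\leq R_0$. Then \eqref{eq:rigid} gives
$(g',j')=(g_1,j_1)$. If $y\in g_0\rim U_{j_0}$, then $y$ and its neighbours lie
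in $g'F_{j'}$ for some successor, by \eqref{eq:cover}. This successor is not
$(g_1,j_1)$, so they lie in $X$. The claim follows.

Call the triple \emph{visible} if $S\cap X=\varnothing$. In that case
\begin{equation}\label{eq:visible}
 \one_{g_0E_{j_0}}=\one_{g_1E_{j_1}}\quad\text{on }S;
\end{equation}
otherwise $S\subset g_0E_{j_0}$. A thread is visible if all its triples are
visible. Fix $i$, and let $W\ni e$ be the set of endpoints of visible threads
from $(e,i)$. Initial parts of visible threads are visible, so $W$ is
quasiconvex.

\emph{Proof of} (W1). Let $y\in\rim E_i$, and take the thread
\eqref{eq:thread}. The point $y$ and its neighbours lie in the set $S$ of each
triple. Since $y\in g_n\rim E_{j_n}$ for all $n$, every triple is visible.
Hence $d(y,W)\leq D+c$.

\emph{Proof of} (W2) \emph{for $\one_W$ and $\one_{E_i}$}. Let
$v,v'\in\Sigma_r$, $(v|v')\geq L$, and $(v|w)\leq r$, with $L$ large in terms
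of $r$ and $D$. Then $(v'|w)\leq r+\delta$. Take visible threads from $(v,i)$
and $(v',i)$ ending within $r$ of $e$. By Lemma~\ref{lem:recognize}, they share
a vertex $(g,j)$ with $|g|\geq L/2$. By uniqueness they also share the next
two vertices. Again by uniqueness, any thread from $(v,i)$ to $w$ agrees with
the first thread as far as these three vertices. Hence $w\in vW$ exactly when
some visible thread beginning with these three vertices ends at $w$. Also, $w$
lies in the set $S$ of every triple up to this point, so \eqref{eq:visible}
gives $\one_{vE_i}(w)=\one_{gE_j}(w)$. Both descriptions apply equally to $v'$.

\emph{Proof of} (W3). Suppose that $(a,b)$ and $(b,a')$ are $r$-forward, with
$(a|a')_b$ very large in terms of $r$ and $D$. Then geodesics of two threads
run along a long segment in opposite directions, at a distance bounded in
terms of $r$. Away from the ends of that segment, the distance is $O(\delta)$.
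This contradicts Lemma~\ref{lem:recognize}.
\end{proof}

\section{\texorpdfstring{$L^p$}{Lp}-unconditionality}

Admissible sets form a Boolean algebra which contains the finite sets and is
invariant under translations.

\begin{theorem}[Main theorem]\label{thm:main}
Let $\Gamma$ be a hyperbolic group of virtual cohomological dimension at most
two, and let $G_1,\dots,G_k$ be an open cover of $\overline\Gamma$. There is a
partition $\Gamma=\cE_1\sqcup\dots\sqcup\cE_k$, with $\cE_i\subset G_i$, such
that every $P_{\cE_i}$ is bounded on $L^p(\widehat\Gamma)$ for all
$1<p<\infty$.
\end{theorem}

\begin{proof}
We may assume that $\Gamma$ is infinite. Let $\Gamma_0$ be a torsion-free
subgroup of finite index. By the theorem of Bestvina and Mess \cite{BM},
$\partial\Gamma_0=\partial\Gamma$ has dimension
$\operatorname{cd}\Gamma_0-1\leq1$. Choose the sets $F_j\subset O_j$ of
Section~4 for $\Gamma_0$ so that each $\overline{O_j}\cap\partial\Gamma$ lies in
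some $G_{i(j)}$. Proposition~\ref{prop:bricks} and Theorem~\ref{thm:wall} give
admissible sets $E_j\subset\Gamma_0\cap O_j$ whose union is cofinite in
$\Gamma_0$.

Let $t$ run over representatives of the right cosets of $\Gamma_0$, and put
$\widetilde E_j=\bigcup_tE_jt$. The projection $P_{\Gamma_0}$ is a conditional
expectation, so $\widetilde E_j$ is admissible in $\Gamma$. It has the same
limit set as $E_j$, so $\widetilde E_j\setminus G_{i(j)}$ is finite. The union
of the $\widetilde E_j$ is cofinite. Correct these finite errors, group the sets
according to $i(j)$, and make them disjoint.
\end{proof}

\begin{corollary}[Branch decompositions]\label{cor:branches}
Let $\Gamma$ be as in Theorem~\ref{thm:main}, with any finite generating set.
\begin{enumerate}
\item For every $A\subset S_n(e)$ there is an admissible set $\cE$ with
$\Lex A\subset\cE\subset\Lthick A$.
\item For every partition $(A_i)$ of $S_n(e)$, the set $\{g:|g|\geq n\}$ has a
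partition into admissible sets $\cE_i\subset\Lthick{A_i}$.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $\Lex A\subset\Lthick A$. If $a\in[e,g]$ and $(g|h)\geq|a|+\delta$, then
every geodesic $[e,h]$ meets $B_\delta(a)$ \cite[Lemma~2.1]{Mei}. Hence $\Lex A$
and $\Gamma\setminus\Lthick A$ have disjoint closures. Apply
Theorem~\ref{thm:main} to the complements of these closures to obtain (i).
The sets given by (i) for the $A_i$ cover $\{g:|g|\geq n\}$, which gives (ii).
\end{proof}

\subsection{Examples}

\begin{example}[Random groups and property (T)]
In Gromov's model at density less than $1/2$, a random group is infinite,
torsion-free, hyperbolic, and of cohomological dimension at most two, with
probability tending to one \cite{Ol}. So Theorem~\ref{thm:main} applies. At
density greater than $1/3$, along relator lengths divisible by three, it also
has property~(T) with probability tending to one \cite{Zu,KK}. No finite-index
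subgroup of such a group acts on a tree without a fixed point. The group is
also one-ended. If Gromov products between different parts of a partition
are bounded, then adjacent points outside a ball lie in the same part, so one
part is cofinite. Thus the nontrivial decompositions of
Theorem~\ref{thm:main} are outside the scope of the bounded-interface criterion
of \cite{Mei}.
\end{example}

\begin{example}[An exact branch which is not admissible]\label{ex:exact}
Let $|\cdot|$ be the standard length on $\mathbb F_2$, and take as generators
all $g$ with $1\leq|g|\leq3$. The new length is $\lceil|g|/3\rceil$. For a
standard letter $a$,
\[
 \Lex{\{a\}}=\{g:g\text{ begins with }a,\ |g|\equiv1\bmod3\}.
\]
Automorphisms permute these four sets transitively. Their union is
$\{g:|g|\equiv1\bmod 3\}$, and the union of the sets $a^{-1}\Lex{\{a\}}$ is
$\{g:|g|\equiv0\bmod 3\}$. If $P_{\Lex{\{a\}}}$ were bounded on $L^p$, then
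$g\mapsto e^{2\pi i|g|/3}$ would be an $L^p$-multiplier. By \cite{GPPW},
$g\mapsto z^{|g|}$ is not an $L^p$-multiplier when
$z\in\mathbb T\setminus\{\pm1\}$ and $1<p\neq2<\infty$. So this branch
projection is unbounded for all such $p$, and one cannot take $\cE=\Lex A$ in
Corollary~\ref{cor:branches}.
\end{example}

\end{document}
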